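\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\rr}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\uno}{\mathbf 1}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{KPZ universality for myopic non-intersecting random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

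\begin{abstract}
Myopic non-intersecting random walks, introduced by Arista, Remenik and Sep\'ulveda, are conditioned at each instant to avoid one another during the next $L$ units of time. We construct the system with infinitely many particles and show that it has explicit determinantal stationary measures and an explicit, strictly concave current. We then prove that for every finite $L$, every density and every fixed asymmetry, the stationary height function converges to the KPZ fixed point. The proof uses no formula for the transition probabilities, and it applies to a general class of order preserving exclusion processes with Gibbs stationary measures. Its main step shows that the KPZ fixed point is isolated among the possible scaling limits of such systems.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and motivation}

There are two classical ways of keeping random walks on $\zz$ apart. Suppressing jumps onto occupied sites gives the exclusion process. Its totally asymmetric version, TASEP, is the basic model of the KPZ universality class, and its scaling limit defines the \emph{KPZ fixed point} \cite{MQR}. Conditioning the walks never to meet gives instead a discrete version of Dyson Brownian motion \cite{KOR}, which has long range repulsion and the rigid statistics of random matrix eigenvalues.

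Arista, Remenik and Sep\'ulveda \cite{ARS} found a family of Markov chains which joins the two. Their \emph{myopic non-intersecting random walks} (mRW) look a time $L$ ahead, and arise as limits of myopically conditioned diffusions in a strong periodic potential. They become TASEP as $L\to0$ and non-intersecting walks as $L\to\infty$. This raises the question of which large scale behavior holds in between. For $0<L<\infty$ the interaction has infinite range and the dynamics is not a Doob transform, and neither a stationary measure nor an exact solution was available.

The question is an instance of the strong KPZ universality conjecture. Convergence to the KPZ fixed point is known for exactly solvable models, among them the KPZ equation \cite{QS,Vir,Wu} and ASEP \cite{ACH}, and for exclusion processes in a perturbative regime around TASEP (\cite{QS}; see the introduction of \cite{DZ} for the precise scope). For other models at fixed asymmetry, the results we know of give the order of the fluctuations, under concavity assumptions \cite{BKS,LNS} or in a resolvent sense \cite{QV}, and they rely on product stationary measures. When the asymmetry vanishes at the critical rate, one obtains the KPZ equation instead \cite{BG,GJ,GP}, also for some non-product measures \cite{GRS}.

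In this paper we find stationary measures for the mRW and prove that, started from them, it converges to the KPZ fixed point for every finite $L$.

\subsection{The model}

Fix $p\in(\frac12,1]$ and a \emph{foresight} $L\in[0,\infty)$. For $y=(y_1,\dots,y_N)\in\zz^N$, consider independent walks started at the $y_i$ which step right at rate $p$ and left at rate $1-p$. Let $h_L(y)$ be the probability that they are strictly ordered throughout $[0,L]$. In the mRW \cite[Sec.~3.1]{ARS}, particle $i$ steps right at rate $p\,h_L(y+e_i)/h_L(y)$ and left at rate $(1-p)h_L(y-e_i)/h_L(y)$. We will see that $h_L$ does not depend on $p$.

Identify $y$ with its occupation variables $\eta\in\{0,1\}^\zz$, and let $\eta^x$ be $\eta$ with the values at $x$ and $x+1$ exchanged. The rates across the bond $(x,x+1)$ are $pc_x$ and $(1-p)c_x^*$, where
\begin{equation}\label{e.rates}
c_x(\eta)=\eta_x(1-\eta_{x+1})\frac{h_L(\eta^x)}{h_L(\eta)},\qquad
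c^*_x(\eta)=\eta_{x+1}(1-\eta_x)\frac{h_L(\eta^x)}{h_L(\eta)}.
\end{equation}
The \emph{height function} $H_t$ is defined by $H_0(0)=0$ and $H_t(x)-H_t(x-1)=\eta_x(t)$, together with the rule that a jump from $x$ to $x+1$ lowers $H(x)$ by one and the opposite jump raises it by one. We interpolate it linearly. A function of $\eta$ is \emph{H\"older} if it changes by at most $Ce^{-cn}$ when $\eta$ is changed outside $[-n,n]$.

\subsection{Main results}

\begin{thm}\label{t.stat}
The rates \eqref{e.rates} extend to H\"older functions on $\{0,1\}^\zz$, and so define an mRW with infinitely many particles. For $z>0$, the probability measures proportional to $z^{|y|}h_L(y)^2$ on subsets $y$ of $[-n,n]\cap\zz$ converge, as $n\to\infty$, to a measure $\mu_z$ which is stationary for every $p$. It is the determinantal process with kernel
\begin{equation}\label{e.kernel}
\mathsf K(x,y)=\oint_{|w|=1}\frac{dw}{2\pi i\,w^{y-x+1}}\,
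\frac{z(1+w)e^{L(w+w^{-1}-2)}}{1-w+z(1+w)e^{L(w+w^{-1}-2)}}.
\end{equation}
Its density $\rho$, its current $j=\mu_z(c_0)$ and its compressibility $\chi=z\partial_z\rho$ are
\begin{equation}\label{e.current}
\rho=\frac1\pi\int_0^\pi \mathsf n\,dk,\qquad j=\frac1\pi\int_0^\pi \mathsf n\cos k\,dk,\qquad
\chi=\frac2\pi\int_0^\pi \mathsf n(1-\mathsf n)\,dk,
\end{equation}
where $\mathsf n(k)=\big(1+z^{-2}\tan^2(k/2)\,e^{4L(1-\cos k)}\big)^{-1}$. The map $z\mapsto\rho$ is a bijection onto $(0,1)$, and $j''(\rho)<0$ for all $\rho$.
\end{thm}

At $L=0$ this is the Bernoulli measure, with $j=\rho(1-\rho)$. As $L\to\infty$ at fixed density, $\mathsf n$ tends to $\uno_{k<\pi\rho}$, which gives the discrete sine process and $j=\sin(\pi\rho)/\pi$.

For a length scale $\ell$, let $\tau=\ell^{3/2}/(\sqrt{2\chi}\,|j''|)$. Speed up the process by the factor $1/(2p-1)$, so that its mean current is $j$, and set
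\begin{equation}\label{e.scale}
\fh^\ell_t(x)=\frac{H_{\tau t}(\ell x+j'\tau t)-\rho\,(\ell x+j'\tau t)+j\tau t}{\sqrt{\chi\ell}}.
\end{equation}
Let $\mathcal L$ be the directed landscape \cite{DOV}, and let $B$ be an independent two-sided standard Brownian motion. Here is the main result.

\begin{thm}\label{t.main}
Fix $L\in[0,\infty)$, $p\in(\frac12,1]$ and $\rho\in(0,1)$, and start the mRW from the measure $\mu_z$ of density $\rho$. Then
\begin{equation}\label{e.main}
\sqrt2\,\fh^\ell_t(x)\xrightarrow[\ell\to\infty]{}\sup_{y\in\rr}\big(\sqrt2B(y)+\mathcal L(y,0;x,t)\big)
\end{equation}
in distribution, locally uniformly in $x$ and jointly for finitely many times $t$.
\end{thm}

The right hand side is the stationary KPZ fixed point \cite{MQR,NQR}. In particular, the current across a characteristic has fluctuations of order $t^{1/3}$, with the Baik--Rains limit law \cite{BR}. So any finite foresight puts the walks in the KPZ class, however close their local statistics are to those of random matrices.

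We prove Theorem \ref{t.main} for the following class of systems.

\begin{defn}\label{d.gas}
A \emph{monotone gas} is given by rates $c_x,c_x^*\ge0$ which are translates of H\"older functions, are positive exactly when $(\eta_x,\eta_{x+1})$ equals $(1,0)$, respectively $(0,1)$, and satisfy:
\begin{itemize}
\item[(G1)] For the translates $V_y$ of some H\"older function, $c_x(\eta)=c_x^*(\eta^x)\exp\sum_y(V_y(\eta^x)-V_y(\eta))$.
\item[(G2)] For the translates $\vartheta_x$ of some H\"older function, $c_x-c_x^*=\vartheta_x-\vartheta_{x+1}$.
\item[(G3)] If $H\le H'$ and $H(x)=H'(x)$, then $c_x(H)\ge c_x(H')$ and $c_x^*(H)\le c_x^*(H')$.
\end{itemize}
We write $\mu_z$ for the Gibbs measure with formal weight $\prod_yz^{\eta_y}e^{V_y(\eta)}$, and $\rho,j,\chi$ for its density, current and compressibility.
\end{defn}

\begin{thm}\label{t.gen}
The convergence \eqref{e.main} holds for the stationary process with rates $pc_x$ and $(1-p)c_x^*$, for every monotone gas, every $p\in(\frac12,1]$ and every density with $j''(\rho)<0$.
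\end{thm}

The proof has four steps. We first add a symmetric part of strength $\nu$ to the dynamics, and show that every subsequential limit is an order preserving Markov process which solves a weak form of the KPZ equation with some viscosity $\delta\geq0$. Second, we compare two such processes by pairing a forward solution of one with a backward solution of the other. The pairing is conserved up to $b^{-1/2}$ times the overlap, at a small scale $b$, of the gradients of the two solutions. This gives uniqueness when $\delta>0$.

The third step treats $\delta=0$. For the fixed point, one gradient lives on peaks of the profile and the other on valleys. We show that if a process is merely close to the fixed point at all smaller scales, then the overlap is $O(b^{2/3})$, which forces the process to \emph{be} the fixed point. For large $\nu$, the KPZ equation supplies the closeness on a first range of scales, and it then propagates to all larger scales. Finally, analytic continuation in $\nu$ removes the extra symmetric part.

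The pairing of forward and backward solutions is as in \cite{QS}. The second step is modeled on the commutator proof of energy conservation for the Euler equations \cite{CET}, and the third on compactness methods in regularity theory \cite{AL}.

\begin{rem}
Only stationary initial data are treated here; we do not prove the corresponding statement for step or flat data. Propositions \ref{p.adm} and \ref{p.weak} also show that when $p-\frac12$ is of order $\ell^{-1/2}$, the limit is the KPZ equation.
\end{rem}

\section{Construction and stationary measures of the infinite mRW}

In this section we prove Theorem \ref{t.stat} and show that the mRW is a monotone gas. Theorem \ref{t.main} then follows from Theorem \ref{t.gen}.

\subsection{The survival probability}

Let $S$ be the difference at time $L$ of two independent walks started together. For every $p$ we have $\E w^S=e^{L(w+w^{-1}-2)}$. Put
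\[\mathsf M(x,y)=\pp(S<y-x)+\pp(S\le y-x).\]

\begin{lem}\label{l.pf}
For $y_1<\dots<y_N$ we have $h_L(y)^2=\det[\mathsf M(y_i,y_j)]_{i,j}$, and
\begin{equation}\label{e.back}
\textstyle\sum_ih_L(y+e_i)=\sum_ih_L(y-e_i)=(N+\partial_L)h_L(y).
\end{equation}
Moreover, $h_L(y\vee y')h_L(y\wedge y')\ge h_L(y)h_L(y')$ for all $y,y'\in\zz^N$.
\end{lem}

\begin{proof}
The matrix $A_{ij}=\mathsf M(y_i,y_j)-1$ is antisymmetric. Summing the Karlin--McGregor formula over the endpoints shows that $h_L(y)$ is the Pfaffian of $A$ for even $N$, and of $A$ bordered by ones for odd $N$ \cite{Ste}. In both cases the square of this Pfaffian is $\det(A+\uno\uno^{\mathsf T})$. So $h_L$ does not depend on $p$, and the backward equations for $p=1$ and $p=0$ give \eqref{e.back}.

For the last claim, approximate Poisson walks by Bernoulli walks. The transition weights and the indicator of the Weyl chamber are log-supermodular, and this property is preserved by products and marginals \cite{KR}.
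\end{proof}

Pfaffian survival probabilities were used for a fixed time horizon in \cite{KT}, and the weights $h_L^2$ are related to the free boundary Schur process \cite{BBNV}.

\subsection{Quasi-locality}

The deletion argument below is a probabilistic form of an estimate of Araki \cite{Ara}.

\begin{lem}\label{l.local}
Let $\sigma$ be a map which resets $(\eta_0,\eta_1)$ to prescribed values. Then $\log(h_L(\sigma\eta)/h_L(\eta))$ extends from finite configurations to a H\"older function.
\end{lem}

\begin{proof}
Take $p=1$. A \emph{history} is a finite set of jumps, each given by a bond and a time in $[0,L]$, which can be performed in chronological order without a collision. Weight histories by Lebesgue measure on the jump times. The total weight of those starting from $\eta$ is $e^{L|\eta|}h_L(\eta)$. Sample two histories independently according to these weights, from any two finite configurations, and call a bond \emph{quiet} if neither history uses it.

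We claim that $n$ consecutive bonds contain no quiet one with probability at most $e^{-cn}$. Let $W_k=2^{-q_k}$, where $q_k$ is the number of quiet bonds among the first $k$. In each history, grow an interval of bonds starting from bond $k+1$, as follows. Go through the jumps chronologically, and whenever one occurs in or next to the interval, delete it and add its bond to the interval. The remaining jumps form a history, because they occur at sites not yet touched by a deleted jump.

The possible deleted sets which extend the interval $m$ times have total weight at most $(2L)^me^{(m+1)L}/m!$, and deleting one divides $W_k$ by at most $2^{m+1}$. Summing over $m$ in both histories gives $\E W_k\le C\,\E[W_k;\,k+1\text{ is quiet}]$. Hence $\E W_{k+1}\le(1-\frac1{2C})\E W_k$, which proves the claim.

Now let $\eta$ and $\eta'$ agree on $[-n,n]$. Consider pairs of histories with a quiet bond in $[-n,0]$ and another in $[1,n]$. Exchanging their parts between the innermost such bonds is a weight preserving bijection between pairs started from $(\sigma\eta,\eta')$ and pairs started from $(\eta,\sigma\eta')$. Thus, for large $n$,
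\[h_L(\sigma\eta)h_L(\eta')=(1+O(e^{-cn}))\,h_L(\eta)h_L(\sigma\eta').\]
This gives the H\"older bound. Taking $\eta'$ empty outside one fixed large window gives boundedness.
\end{proof}

\subsection{Proof of Theorem \ref{t.stat}}

By Lemma \ref{l.local} the rates are H\"older, and positive when the jump is allowed. So they define a Feller process for which local functions are a core \cite[Ch.~I]{Lig}.

\emph{The mRW is a monotone gas.} The functions $V_x=2\log\big(h_L(\eta\uno_{\le x})/h_L(\eta\uno_{<x})\big)$ are H\"older, and they sum to $2\log h_L$ on finite configurations. This gives (G1). It also identifies the measures in the theorem as finite volume Gibbs measures with empty boundary condition, so they converge to the unique Gibbs measure $\mu_z$. By \eqref{e.back}, for finite configurations we may define
\[\textstyle\vartheta_x=\sum_{y\ge x}(c_y-c_y^*)=-\sum_{y<x}(c_y-c_y^*).\]
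The first expression controls the dependence on sites far to the left and the second that on sites far to the right, so $\vartheta_x$ is H\"older. This is (G2). Two ordered height functions on a window can be continued to ordered height functions of finite configurations, equal to each other far to the left and far to the right. So (G3) follows from the last claim of Lemma \ref{l.pf}, by continuity.

\emph{Stationarity.} This step is valid for any monotone gas, and follows \cite{KLS}. Let $\cG f=\sum_xc_x(f(\eta^x)-f)$, and define $\cG^*$ in the same way from $c^*$. For local $f$ and $g$, (G1) and (G2) give
\[\mu_z(g\,\cG f)-\mu_z(f\,\cG^*g)=\lim_{n\to\infty}\mu_z\big(fg\,(\vartheta_{n}-\vartheta_{-n})\big)=0.\]
So $\mu_z$ is stationary, and time reversal exchanges $\cG$ and $\cG^*$.

\emph{The kernel.} Let $\mathsf M_n$ be the restriction of $\mathsf M$ to $[-n,n]$. By Lemma \ref{l.pf}, the finite volume weights are the principal minors of $z\mathsf M_n$. So the measure is determinantal with kernel $I-(I+z\mathsf M_n)^{-1}$ \cite{BoR}. The symmetric part of $\mathsf M_n$ is $\uno\uno^{\mathsf T}\ge0$, so $\|(I+z\mathsf M_n)^{-1}\|\le1$ on $\ell^2$. For $0<|w|<1$,
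\[\widehat{\mathsf M}(w):=\sum_d\mathsf M(0,d)w^d=\frac{1+w}{1-w}\,e^{L(w+w^{-1}-2)}.\]
At $w=e^{ik}$ this equals $i\cot(k/2)e^{-2L(1-\cos k)}$. Hence $1/(1+z\widehat{\mathsf M})$ is analytic near the unit circle, and the Toeplitz matrix with this symbol has exponentially decaying entries. Apply $I+z\mathsf M_n$ to one of its columns, at distance $d$ from $\pm n$, and use the norm bound. This shows that the column differs from that of $(I+z\mathsf M_n)^{-1}$ by $O(\sqrt ne^{-cd})$ in $\ell^2$. We obtain \eqref{e.kernel}. The real part of its symbol is $\mathsf n$, which gives $\rho$ and $\chi$.

\emph{The current.} By \eqref{e.back}, the finite volume mean of $\sum_xc_x-|\eta|$ is
\[\tfrac12\partial_L\log\det(I+z\mathsf M_n)=\tfrac12\operatorname{tr}\big[z\,\partial_L\mathsf M_n\,(I+z\mathsf M_n)^{-1}\big].\]
The matrix $\partial_L\mathsf M$ has the bounded symbol $2(\cos k-1)\widehat{\mathsf M}$. Dividing by $2n$ and using the column estimate gives $j-\rho=\frac1\pi\int_0^\pi(\cos k-1)\mathsf n\,dk$, as claimed.

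Finally, $z\partial_z\mathsf n=2\mathsf n(1-\mathsf n)$. So $\rho$ increases from $0$ to $1$, and $j'(\rho)$ is the mean of $\cos k$ under the probability density proportional to $\mathsf n(1-\mathsf n)$. Under the same density, $z\partial_zj'=-4\Cov(\cos k,\mathsf n)$. This is negative because both functions are strictly decreasing. \qed

\section{Scaling limits of monotone gases}

From now on we fix a monotone gas and a density with $j''<0$, and write $\mu=\mu_z$. We consider the stationary processes with generators
\[\cG_\nu=\cG+\nu(\cG+\cG^*),\qquad\nu\ge0,\]
and define $\fh^\ell$ by \eqref{e.scale}. Theorem \ref{t.gen} concerns $\nu=(1-p)/(2p-1)$. We call $\delta=\nu j\tau/(\chi\ell^2)\asymp\nu\ell^{-1/2}$ the \emph{viscosity}.

By (G3), processes driven by the same Poisson clocks and uniform marks preserve any inequalities $H+a\le H'\le H+a'$. Call a function $u$ of the heights \emph{topical} if it is increasing and $u(H+a)=u(H)+a$. Such a function is $1$-Lipschitz in the uniform norm. The semigroup and its time reversal both preserve this class. Heights matter only up to an additive constant, and conditioning on some of them always means conditioning on their differences.

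\subsection{Static estimates}

We use the standard theory of Gibbs measures with H\"older potentials \cite[Chs.~2--4]{PP}:
\begin{itemize}
\item Changing one site changes weights by a bounded factor. The joint law of two complementary half-lines has density bounded above and below with respect to the product of its marginals.
\item Changing a boundary condition at distance $d$ from an interval changes the conditional probabilities inside it by a factor $1+O(e^{-cd})$.
\item The pressure and the means of H\"older functions are analytic in $\log z$. Particle counts satisfy Gaussian tail bounds and an invariance principle with variance $\chi>0$, uniformly in the boundary condition.
\end{itemize}
For a H\"older function $f$, let $f_x$ be its translates and $\bar f(\cdot)$ its mean as a function of the density. By (G1), $\mu((c_0-c_0^*)\eta_y)=j(\uno_{y=0}-\uno_{y=1})$. So (G2) gives $\Cov(\vartheta_0,\eta_y)=j\uno_{y=0}$, and therefore
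\begin{equation}\label{e.einstein}
\bar\vartheta'(\rho)=j/\chi.
\end{equation}

Let $\cF_{x,b}$ be generated by the heights $H(y)$ with $|y-x|\ge b$, and let $\zeta_{x,b}=\frac{H(x+b)-H(x-b)}{2b}-\rho$.

\begin{lem}\label{l.ens}
Suppose $\bar f(\rho)=\bar f'(\rho)=0$, and let $q_{x,b}=\frac12\bar f''(\rho)\big(\zeta_{x,b}^2-\frac{\chi}{2b}\big)$. Then
\[\E[f_x\mid\cF_{x,b}]=q_{x,b}+O\big(|\zeta_{x,b}|^3+b^{-3/2}\big).\]
\end{lem}

\begin{proof}
We may assume that $\zeta=\zeta_{x,b}$ is small. Change the fugacity to the value $e^\theta$ which gives density $\rho+\zeta$; this does not affect the conditional law. Let $N$ be the number of particles in the block, and $\hat f(\theta)$ the mean of $f$ at fugacity $e^\theta$. Condition on the sites outside the block. For small $\omega$, analytic perturbation theory of the transfer operator gives
\[\E e^{i\omega N}=a(\omega)e^{2b\Lambda(\omega)}+O(e^{-cb}),\qquad
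\E f_xe^{i\omega N}=\hat f(\theta+i\omega)\,a(\omega)e^{2b\Lambda(\omega)}+O(e^{-cb}).\]
Here $\Lambda(\omega)$ is the pressure at $\theta+i\omega$ minus that at $\theta$, and $a$ is analytic and uniformly bounded, with $a(0)=1$. For the other $\omega\in[-\pi,\pi]$ both expectations are $O(e^{-cb})$, since the empty and full configurations rule out periodicity. Fourier inversion at $N=2b(\rho+\zeta)$ and Laplace's method give
\[\E[f_x\mid\cF_{x,b}]=\hat f(\theta)-\frac{\hat f''(\theta)}{4b\,\chi(\rho+\zeta)}+O\big(|\hat f'(\theta)|b^{-1}+b^{-3/2}\big).\]
Now expand in $\zeta$.
\end{proof}

\begin{lem}\label{l.fkg}
Let $\Gamma\subset\zz$ have finite complement. The law of $H$ given $H|_\Gamma$ is positively associated, is stochastically increasing in $H|_\Gamma$, and has log-concave one-site marginals. The monotonicity also holds when $\Gamma$ is a half-line or an interval. In all these cases, conditional expectations of topical functions are topical.
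\end{lem}

\begin{proof}
By (G1) and (G3), the law of one height given all the others is increasing in them. Holley's coupling gives monotonicity and association. Apply it also with $H(x)$ restricted to $\{m,m+1\}$, comparing the data $H|_\Gamma$ and $H|_\Gamma+1$. For the marginal $\mathsf p$ of $H(x)$ this gives $\mathsf p(m+1)/\mathsf p(m)\le\mathsf p(m)/\mathsf p(m-1)$. For a half-line or an interval, impose in addition common heights near $\pm\rho n$ at $\pm n$, on the free sides. Then let $n\to\infty$, using the equivalence of ensembles.
\end{proof}

\subsection{A Boltzmann--Gibbs principle for monotone functions}

The next two lemmas give a version of the second order Boltzmann--Gibbs principle of \cite{GJ}. Monotonicity takes the place of the Dirichlet form, which makes the estimate uniform in $\nu$.

\begin{lem}\label{l.russo}
Let $u$ be topical, $I$ an interval of $\ell$ sites and $K\ge1$. For every $q$,
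\[\sum_{x\in I}\E\Cov(u,H(x)\mid\cF_{x,b})\le CK^4b^2+C_q\,\ell bK^{-q}.\]
\end{lem}

\begin{proof}
We treat each residue class modulo $b$ separately. Let $\Gamma$ consist of the class and of all sites very far from $I$. Put $Y=H|_\Gamma$ and $U=\E[u\mid Y]$. By Lemma \ref{l.fkg}, conditioning on fewer heights increases the mean conditional covariance of two increasing functions. So the term $x$ is at most $\E\Cov(U,Y_x\mid Y_y,\,y\ne x)$.

Let $\nabla_xU=U(Y+e_x)-U(Y)$, or $0$ if $Y+e_x$ is not a possible configuration, and let $n_x=Y_{x+b}-Y_x$. Extend $U$ to a topical function of all integer sequences, by $Y'\mapsto\sup_Y(U(Y)+\inf(Y'-Y))$. By telescoping,
\[\textstyle\sum_x\E\big[U(Y+\uno_{\ge x})-U(Y+\uno_{>x})\big]\le1.\]
Removing one of the $n_x$ particles in $(x,x+b]$ changes the weight by a bounded factor. So the law of $Y+\uno_{>x}$ dominates $cn_x/b$ times the law of $Y$, and we get $\sum_x\E[(n_x/b)\nabla_xU]\le C$. If $|n_x-\rho b|\le K\sqrt b$ and $\nabla_xU\ne0$, then $n_x\geq1$ and hence $n_x/b\ge cK^{-2}$.

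Let $\mathsf p$ be the conditional law of $Y_x$. The conditional covariance equals
\[\textstyle\sum_{m<m'}\mathsf p(m)\mathsf p(m')\,(U(m')-U(m))\,(m'-m).\]
Since $U$ is $1$-Lipschitz, pairs for which one value has $|n_x-\rho b|>K\sqrt b$ contribute at most $C_qbK^{-q}$ in mean. For $m\le i\le m'$, unimodality gives $\mathsf p(m)\mathsf p(m')\le\mathsf p(i)(\mathsf p(m)+\mathsf p(m'))$. So the other pairs contribute at most $CK^2b\,\E[\nabla_xU;\,|n_x-\rho b|\le K\sqrt b]$ in mean. Summing over $x$ and over the $b$ classes gives the result.
\end{proof}

\begin{lem}\label{l.bg}
Let $f$ be as in Lemma \ref{l.ens}, let $|a_x|\le1$ be supported on $\ell$ consecutive sites, and let $u\in L^2(\mu)$ be a difference of two topical functions. Then $|\E[u\sum_xa_xf_x]|\le C\sqrt\ell$. For fixed $\kappa\in(0,1)$, as $\ell\to\infty$,
\[\Big|\E\Big[u\sum_xa_x\big(f_x-q_{x,\lfloor\kappa\ell\rfloor}\big)\Big]\Big|\le C\kappa^{1/4}\sqrt\ell+o\big(\sqrt\ell+\|u\|_2\big).\]
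\end{lem}

\begin{proof}
Let $M_{x,b}=\E[f_x\mid\cF_{x,b}]$. For $b<b'\le2b$ we have
\[\E[u(M_{x,b}-M_{x,b'})]=\E\Cov(u,M_{x,b}\mid\cF_{x,b'}).\]
We bound the sum over $x$ of the right hand side for topical $u$. Two estimates are available. First, the Lipschitz property gives
\begin{equation}\label{e.crude}
\E|\Cov(u,W\mid\cF_{x,b'})|\le C\sqrt b\,\|W\|_2.
\end{equation}
Second, suppose that changing $H(y)$ by one changes $W$ by at most $\alpha_y$. Then $\sum_y\alpha_yH(y)\pm W$ are increasing, so association gives, as in \cite{New},
\begin{equation}\label{e.newman}
\E|\Cov(u,W\mid\cF_{x,b'})|\le\sum_{|y-x|<b'}\alpha_y\,\E\Cov(u,H(y)\mid\cF_{y,4b}).
\end{equation}

Let $b\le\ell$ and $K=(\ell/b)^{1/28}$. Multiply $M_{x,b}$ by a Lipschitz cutoff function of $\sqrt b\,\zeta_{x,b}/K$. By \eqref{e.crude}, this changes the sum by $O(\sqrt b)$. Now split $M_{x,b}$ into $q_{x,b}$ and a remainder.

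After the cutoff, $q_{x,b}$ depends on two heights, with $\alpha_y\le CK^2b^{-3/2}$. By \eqref{e.newman} and Lemma \ref{l.russo}, it contributes at most $C(b\ell)^{1/4}$. For the remainder, Lemma \ref{l.ens} allows us to take $\alpha_y=C\min(K^3b^{-3/2},e^{-cd})$ at distance $d$ outside the block. So it contributes at most $C(b\ell)^{1/4}\log(2b)$. By \eqref{e.crude}, it also contributes at most $C\ell/b$. The smaller of these two bounds sums to $o(\sqrt\ell)$ over a geometric sequence of scales.

The initial term $f_x-M_{x,1}$ is handled in the same way by \eqref{e.newman}. Summing up to $b=\lfloor\kappa\ell\rfloor$, where $\|M_{x,b}-q_{x,b}\|_2\le Cb^{-3/2}$, gives the second claim. For the first, continue to $b=\infty$: by \eqref{e.crude}, a scale $b\ge\ell$ contributes at most $C\ell b^{-1/2}$.
\end{proof}

Write $h(\phi)=\int h\phi$ and $\phi_M=M^{-1}\phi(\cdot/M)$. A \emph{cylinder function} is a Lipschitz function of finitely many integrals of $h$ against compactly supported finite measures.

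Let $\hat c_x=c_x-j-j'(\eta_x-\rho)$. For $\phi\in C_c^\infty$, the drift of $\fh^\ell_t(\phi)$ is
\begin{equation}\label{e.drift}
-\frac1{\sqrt2\chi|j''|}\sum_x\tilde\phi_x\big(\hat c_x+\nu(\vartheta_x-\vartheta_{x+1})\big)+O_{L^2}(\ell^{-1/2}),
\end{equation}
where $\tilde\phi_x$ is the average of $\phi((\cdot-j'\tau t)/\ell)$ against the unit hat function at $x$. Indeed, the centering and the moving frame cancel the constant and linear parts of $c_x$.

\begin{lem}\label{l.tight}
For bounded $t$ and $\delta$, and for $M\ge1$, the following hold uniformly in large $\ell$.
\begin{itemize}
\item[(a)] $\E(\fh^\ell_t(\phi_M)-\fh^\ell_0(\phi_M))^2\le C_\phi\,tM^{-1/2}$.
\item[(b)] If $f$ is a cylinder function, then $\E[f(\fh^\ell_t)\mid\fh^\ell_0]$ is within $C_fM^{-1/4}$ in $L^2$ of its conditional expectation given $\fh^\ell_0|_{[-M,M]}$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Call the increment $X_t$. By monotonicity of the reversed process, $\sqrt\ell\,\E[X_t\mid\fh^\ell_t]$ is a bounded multiple of a difference of topical functions. So by Lemma \ref{l.bg}, the terms $\hat c_x$ contribute $O(M^{-1/2})$ to $\frac d{dt}\E X_t^2$. The rest of the drift is $O(M^{-3/2})$ in $L^2$, and the quadratic variation has rate $O(M^{-1})$. This gives (a).

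(b) Let $\cF_n$ be generated by the heights up to site $n$, and let $\xi_n=\eta_n-\E[\eta_n\mid\cF_{n-1}]$. By Lemma \ref{l.fkg}, the martingale increments of a topical function are $Q_n\xi_n$, with $Q_n\in[0,1]$ predictable. Let $\gamma_n=\sum_{m>n}\E[\eta_m-\rho\mid\cF_n]$, which is H\"older. The martingale $H(n)-\rho n+\gamma_n$ is increasing in the heights. Writing its increments as $\kappa_n\xi_n$, we have
\begin{equation}\label{e.gordin}
\eta_n-\rho=\kappa_n\xi_n+\gamma_{n-1}-\gamma_n.
\end{equation}

We claim that $\kappa_n\ge c>0$. Couple monotonically the continuations after $\eta_n=0$ and after $\eta_n=1$. With probability at least $c^k$, the lower one has no particle in the next $k$ sites. In that case the upper one lies above the profile with $\eta_n=1$ followed by $k$ empty sites. So at time $n+k$ the two martingales differ by at least $1-Ce^{-ck}$. A large fixed $k$ proves the claim.

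Let $s_n=\E[Q_n\kappa_n\xi_n^2]\geq0$ for the topical function $\sqrt{\chi\ell}\,\E[\fh^\ell_t(0)\mid\fh^\ell_0]$. Take a probability density $\phi$ on $[-1,0]$, and $\psi\ge0$ supported in $[1,6]$ and equal to one on $[2,5]$. Let $X$ be the increment in (a), and let $X'=\int\psi(x/M)\,d(\fh^\ell_t-\fh^\ell_0)(x)$. After an integration by parts, (a) applies to $X'$ too, so $|\E XX'|\le CM^{-1/2}$. On the other hand,
\[\textstyle-\E XX'=\E\big[X\int\psi(\cdot/M)\,d\fh^\ell_0\big]+\E\big[(-X)\int\psi(\cdot/M)\,d\fh^\ell_t\big].\]
Insert \eqref{e.gordin}. After summation by parts, the terms $\gamma_n$ contribute $O(M^{-1/2})$. By translation invariance, what remains of the first expectation is at least $(\chi\ell)^{-1}\sum_{n/(M\ell)\in[5/2,7/2]}s_n$. By time reversal, what remains of the second is nonnegative. Summing over a geometric sequence of values of $M$, we obtain
\[\textstyle\sum_{n\ge 3M\ell}\E Q_n^2\xi_n^2\le C\ell M^{-1/2}.\]
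This controls the dependence on sites far to the right, and the left side is symmetric. The two bounds combine because $\mu$ is comparable to the product of its marginals on the window and on its two sides. Finally, a cylinder function is a combination of topical ones whose coefficients $Q_n$ are bounded by a constant times averages of those just treated.
\end{proof}

\subsection{Admissible processes}

Now let $h$ be a two-sided standard Brownian motion; $L^2$ refers to its law. Let $w$ be a topical function of $h$ with $w-h(0)\in L^2$. Its derivative in a direction $\varphi$, with $\varphi'$ compactly supported, exists almost surely and equals $\pi_w(\varphi)$ for a random probability measure $\pi_w=\pi_w(h;\cdot)$. There is no mass at infinity, since $\E\pi_w(\varphi)-\varphi(0)=\E[(w-h(0))\int\varphi'dh]$ tends to zero as $\varphi$ is translated away. If $w$ is only known to be monotone almost surely in each such direction, we use the version given by the limsup of its conditional expectations on finite grids, which is topical everywhere.

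A function $u$ of the increments of $h$ is \emph{dominated} if $Cw\pm u$ are increasing for some such $w$. Its derivative is then a signed measure with $|\pi_u|\le C\pi_w$. Products of bounded dominated functions are dominated. The derivative of $u$ with respect to the white noise $dh$ is $Q_u(y)=\pi_u((y,\infty))$. With $\eta_\kappa(y)=(h(y+\kappa)-h(y-\kappa))/2\kappa$, Gaussian integration by parts gives
\begin{equation}\label{e.N}
\cN(u;\phi):=\lim_{\kappa\to0}\E\Big[u\int\phi\,\big(\eta_\kappa^2-\tfrac1{2\kappa}\big)\Big]=\E\int Q_u\,\phi\,dh=\E\int\pi_u(dx)\int_{-\infty}^x\phi\,dh.
\end{equation}
All integrals against $dh$ here are pathwise, since the integrands have bounded variation. Put $\lambda=2^{-3/2}$.

\begin{defn}\label{d.adm}
A Markov process $\fh_t$ on $C(\rr)$, with kernels $P_t$, is \emph{admissible with viscosity $\delta\ge0$} if the following hold.
\begin{itemize}
\item[(A1)] $P_t$ commutes with translations and with adding constants, and $\fh_t-\fh_t(0)$ is a standard Brownian motion. The reversed process is Markov, with kernels $P_t^*$. The bound of Lemma \ref{l.tight}(a) holds.
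\item[(A2)] Let $\varphi$ be Lipschitz, with $\varphi'$ compactly supported. For almost every $h$, one can couple $k\sim P_t(h,\cdot)$ and $k'\sim P_t(h+\varphi,\cdot)$ so that $\min\varphi\le k'-k\le\max\varphi$. The same holds for $P_t^*$.
\item[(A3)] Let $g$ be a bounded cylinder function of the increments, and $u_t=P_t^*g$. Let $\Psi=F(h(\phi_1),\dots,h(\phi_n))$, where $\phi_i\in C_c^\infty$, $\int\phi_i=0$, and $F$ has bounded derivatives of orders one to three. Then, in integrated form,
\[\frac d{dt}\E[u_t\Psi]=\lambda\sum_i\cN(u_t\,\partial_iF;\phi_i)+\delta\,\E[u_t\,\mathsf S\Psi],\]
where $\mathsf S\Psi=\sum_i\partial_iF\,h(\phi_i'')+\sum_{i,l}\partial_{il}F\int\phi_i\phi_l$. The same holds for $u_t=P_tg$, with $-\lambda$ in place of $\lambda$.
\end{itemize}
\end{defn}

By (A2), $P_t$ and $P_t^*$ preserve topical functions and domination. By (A1), they act on $L^2$ functions of the increments as strongly continuous, mutually adjoint contraction semigroups. This action determines the process: if $\int\phi=1$, then $\fh_t(\phi_M)-\fh_0(\phi_M)\to0$ as $M\to\infty$, so the heights can be recovered from the increments.

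\begin{prop}\label{p.adm}
Suppose $\ell\to\infty$ and $\nu$ varies so that the viscosity converges to $\delta<\infty$. Along a subsequence, $\fh^\ell$ converges to an admissible process with viscosity $\delta$, in the sense of Theorem \ref{t.main}.
\end{prop}

\begin{proof}
The invariance principle and Lemma \ref{l.tight}(a) give tightness at each time and equicontinuity in probability in $t$. So a subsequence converges. Let $f$ be a topical cylinder function. By Lemma \ref{l.tight}(b), $\E[f(\fh^\ell_t)\mid\fh^\ell_0]$ is uniformly close to a function of a bounded window, and this function is $1$-Lipschitz by Lemma \ref{l.fkg}. By Arzel\`a--Ascoli, the conditional expectation converges jointly with $\fh^\ell_0$ to a function of $\fh_0$. Hence the Markov property passes to the limit, in both directions of time. This gives (A1).

For (A2), sample $\eta$ from $\mu$ outside a window containing the support of $\varphi'$. Fill in the window in two ways: with the conditional law, and with that law tilted by $\exp\int\varphi'd\fh^\ell_0$. By the invariance principle and the Cameron--Martin theorem, the two can be coupled so that the difference of the rescaled heights tends to $\varphi$ in probability, uniformly on $\rr$. Run both with the same clocks and take a subsequential limit. The densities of the tilt are uniformly integrable, so the limit has the required marginals.

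For (A3), apply Dynkin's formula to $\E[g(\fh^\ell_0)\Psi(\fh^\ell_t)]$. Jumps of $\fh^\ell_t(\phi_i)$ have size $O(\ell^{-3/2})$. So the third order Taylor terms vanish and, by the law of large numbers, the second order terms give $\delta\sum\partial_{il}F\int\phi_i\phi_l$.

In the first order terms, \eqref{e.drift} is tested against $\partial_iF\cdot\E[g(\fh^\ell_0)\mid\fh^\ell_t]$. This is $O(\ell^{-1/2})$ times a difference of topical functions of $H$, so Lemma \ref{l.bg} applies. Sum the terms $\vartheta_x$ by parts. By \eqref{e.einstein} and the first bound of that lemma, we may replace $\vartheta_x$ by $(j/\chi)\eta_x$ at a cost $O(\nu/\ell)$, and this gives $\delta\sum\partial_iF\,h(\phi_i'')$. By the second bound, we may replace $\sum_x\tilde\phi_x\hat c_x$ by $\frac12j''\chi\int\phi\,(\eta_\kappa^2-\frac1{2\kappa})$ at a cost $O(\kappa^{1/4})+o(1)$. Let $\ell\to\infty$ and then $\kappa\to0$. The reversed process is treated in the same way, with $-c_x^*$ in place of $c_x$.
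\end{proof}

We need two examples, both obtained by applying Proposition \ref{p.adm} to simple exclusion at density $\frac12$.

For $\delta>0$, the limit is the Cole--Hopf solution of $\partial_t\fh=\delta\partial_x^2\fh+\lambda(\partial_x\fh)^2+\sqrt{2\delta}\,\xi$, with $\xi$ a space-time white noise \cite{BG}. We denote it by $P^\delta$.

For $\nu=0$, the limit is the KPZ fixed point divided by $\sqrt2$ \cite{MQR,NQR}. We denote it by $P^0$. With $\cA_t(y,x)=2^{-1/2}\mathcal L(y,0;x,t)$, the kernels $P^0_t$ and $P_t^{0*}$ send $h$ to
\begin{equation}\label{e.var}
\sup_y\big(h(y)+\cA_t(y,\cdot)\big)\qquad\text{and}\qquad\inf_y\big(h(y)-\cA_t(y,\cdot)\big)
\end{equation}
respectively. The second formula holds because time reversal of TASEP exchanges particles and holes.

As $\delta\to0$, the law $P^\delta_t(h,\cdot)$ converges weakly to $P^0_t(h,\cdot)$ for every continuous $h$ of at most linear growth \cite{Wu}; see also \cite{QS,Vir}.

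\section{From admissible processes to the KPZ fixed point}

\subsection{A priori bounds}

Let $\cC$ be the set of functions of the increments of $h$ on $[-1,1]$ which are bounded by one and $1$-Lipschitz in the uniform norm.

\begin{lem}\label{l.tails}
Let $P$ be admissible with $\delta\le1$. For every $q$ and all $M\geq1$, the following hold with constants depending only on $q$.
\begin{itemize}
\item[(a)] Let $t\le1$, and let $w_t$ be the image of the function $h(0)$ under $P_t$ or $P_t^*$. Then $\E\pi_{w_t}(\{|x|>M\})\le C_qM^{-q}$.
\item[(b)] For $f\in\cC$, the function $P_1f$ is within $C_qM^{-q}$ in $L^2$ of its conditional expectation given $h|_{[-M,M]}$. Conditioning only on a grid of mesh $\varepsilon$ in $[-M,M]$ adds an error $C\sqrt\varepsilon$.
\item[(c)] If $\delta=0$ and $D=\fh_1-\fh_0$, then $\|D(x)-D(0)\|_q\le C_q$ for all $x$. Moreover $\sup_{|x|\le M}|D(x)-D(0)|>K$ has probability at most $C_qMK^{-q}$.
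\end{itemize}
\end{lem}

\begin{proof}
(a) Let $a(M)=\sup_{t\le1}\E\pi_{w_t}((M,\infty))$. Take a smooth probability density $\Phi$ on $[1,2]$. Use (A3) with $\Psi=\int\Phi_M\,dh$, for which $\E[u\Psi]=\E\int\Phi_MQ_u$, and with $g$ a truncation of $h(0)-h(x')$. By \eqref{e.N} and H\"older's inequality, the right hand side of (A3) is at most
\[C_\varepsilon M^{-3/2}\big(\E|\pi_{u_t}|((M,\infty))\big)^{1-\varepsilon}.\]
Remove the truncation and let $x'\to-\infty$. We get $a(2M)\le C_\varepsilon M^{-3/2}a(M)^{1-\varepsilon}$ for every $\varepsilon>0$. Iterating this gives decay faster than any power. The left tail is treated in the same way.

(b) Replace $f(h)$ by its value at the linear interpolation of $h$ on a grid of mesh $M^{-3q}$. The new function is dominated with a constant polynomial in $M$. So the first claim follows from (a), with a larger exponent, and the Gaussian Poincar\'e inequality. The second claim follows from the same inequality, since $Q_{P_1f}$ has total variation at most one by (A2).

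(c) Let $\phi$ be the difference of two unit bumps centered at $x$ and at $0$, and let $X_t=\fh_t(\phi)-\fh_0(\phi)$. Use (A3) with $g=e^{-i\theta h(\phi)}$ and $\Psi=e^{i\theta h(\phi)}$, and integrate over $\theta$. For a Schwartz function $F$ this gives
\[\tfrac d{dt}\E F(X_t)=\lambda\,\cN(U_t;\phi),\qquad U_t=\E[F'(X_t)\mid\fh_t].\]
By (A2), the total mass of $|\pi_{U_t}|$ is at most $C\,\E[|F''(X_t)|\mid\fh_t]$. Now let $F$ approximate $X^{2n}$, which is allowed because $X_t$ is a difference of two Gaussian variables. By \eqref{e.N},
\[\textstyle\E X_t^{2n}\le C_n\int_0^t(\E X_s^{2n})^{1-1/n}ds,\]
uniformly in $x$. So all moments of $X_1$ are bounded. Both claims follow, because $\fh_0$ and $\fh_1$ have Brownian increments.
\end{proof}

\subsection{A commutator estimate}

Let $m=b^{-1}m_1(\cdot/b)$, where $m_1$ is a smooth even probability density on $[-1,1]$ with nonnegative Fourier transform. Let $\hat\eta,\xi,\xi'$ be independent stationary Gaussian fields, whose covariance operators are convolution with $m$ for $\hat\eta$, and the identity minus this convolution for $\xi$ and $\xi'$. Define
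\[d\hat h=\hat\eta,\qquad dh=\hat\eta+\xi,\qquad dh'=\hat\eta+\xi'.\]
Then $h$ and $h'$ are Brownian motions. Up to a constant, $h-h'$ is a stationary Gaussian process with variance $Cb$. Let $o_b(x)$ be the sum of the oscillations of $h,h',\hat h$ on $[x-3b,x+3b]$.

The operator $\cQ v(h)=\E[v(h')\mid h]$ is the second quantization of convolution with $m$. It is self-adjoint, and
\begin{equation}\label{e.Q}
\textstyle\|v-\cQ v\|_2^2\le\E\int Q_v\,(Q_v-m*Q_v)\le Cb\,\E\big[|\pi_v|(\rr)^2\big].
\end{equation}

\begin{lem}\label{l.comm}
Let $P$ and $\tilde P$ be admissible with the same viscosity $\delta\le1$. Let $f,g$ be bounded cylinder functions of the increments, and put $u_t=P_t^*g$ and $v_t=\tilde P_{1-t}f$. Then $\E[u_t\,\cQ v_t]$ is absolutely continuous on $[0,1]$, and
\[\Big|\frac d{dt}\E[u_t\,\cQ v_t]\Big|\le\frac Cb\,\E\iint_{|x-x'|\le2b}o_b(x)\,|\pi_{u_t}|(h;dx)\,|\pi_{v_t}|(h';dx').\]
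\end{lem}

\begin{proof}
Write $u=u_t(h)$ and $v=v_s(h')$. If $v$ is a cylinder function, then $\cQ v$ is an allowed test function in (A3). The resulting nonlinear term is $\lambda$ times the limit of $\E[u\int(m*\pi_v)(\eta_\kappa^2-\frac1{2\kappa})]$. Insert $dh=\hat\eta+\xi$, and integrate by parts once in $\xi$ in the terms which contain it. The limit becomes
\begin{equation}\label{e.split}
\E\Big[u\int(m*\pi_v):\!\hat\eta^2\!:dy\Big]+\E\int(Q_u-m*Q_u)\,(m*\pi_v)\,d(h+\hat h),
\end{equation}
where the colons denote Wick powers.

This expression involves $v$ only through $\E[m*\pi_v(y)\mid\hat\eta]$ and its derivative in $y$. By integration by parts in $\xi'$, these depend continuously on $v\in L^2$. Their tails in $y$ are controlled by Lemma \ref{l.tails}(a). Also $\mathsf S\cQ$ is bounded and self-adjoint: on each Wiener chaos it is the multiplier $-\sum_ik_i^2\prod_l\hat m(k_l)$, and $k^2\hat m\le C_b(1-\hat m)$.

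Approximating $v_s$ by its conditional expectations on grids, we conclude that (A3) holds with $\Psi=\cQ v_s$, and that its right hand side is continuous in $s$. The same is true with the roles of $u$ and $v$ exchanged. So we may apply the product rule. The viscous terms cancel. The derivative is therefore $\lambda$ times the sum of \eqref{e.split} and of the same expression with $(u,h)$ and $(v,h')$ exchanged.

The two leading terms cancel. Indeed, $\hat\eta(y)$ and $\hat\eta'(y)$ are uncorrelated, so integration by parts in $\hat\eta$ gives
\[\E\big[(u\,m*\pi_v+v\,m*\pi_u)(y):\!\hat\eta^2(y)\!:\big]=-\E\big[uv:\!\hat\eta^2(y)\!:\hat\eta'(y)\big]=-\tfrac13\partial_y\E\big[uv:\!\hat\eta^3(y)\!:\big],\]
and the last expectation tends to zero as $|y|\to\infty$.

In the second term of \eqref{e.split}, the integrand is the integral against $\pi_u(dx)\pi_v(dx')$ of the function $(\uno_{<x}-m*\uno_{<x})\,m(\cdot-x')$. This function is supported in $[x-b,x+b]$, has total variation at most $C/b$, and vanishes unless $|x-x'|\le2b$. The bound follows.
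\end{proof}

\begin{prop}\label{p.weak}
For $\delta>0$, the only admissible process with viscosity $\delta$ is $P^\delta$.
\end{prop}

\begin{proof}
By scaling we may assume $\delta\le1$. Take $\tilde P=P^\delta$ in Lemma \ref{l.comm}. By the Cole--Hopf formula, the derivative of $\fh_s(x)$ in the initial profile is the probability density proportional to $e^{\lambda h(y)/\delta}Z(y,0;x,s)$, where $Z$ is the Green function of the stochastic heat equation. The ratio of $Z$ to the heat kernel has bounded moments of all positive and negative orders for bounded times \cite{AJRS}. So, for $t$ away from $1$, the measure $|\pi_{v_t}|$ has a density whose moments have Gaussian decay in $y$.

On a unit interval, H\"older's inequality bounds the mass of a subinterval of length $4b$ by $Cb^{3/4}$ times the $L^4$ norm of the density. The supremum of $o_b$ there is $O(b^{1/3})$ in every moment. So the bound in Lemma \ref{l.comm} is $O(b^{1/12})$. Letting $b\to0$ shows that $\E[u_tv_t]$ is constant, and hence $P_1=P_1^\delta$. The same argument works for shorter times.
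\end{proof}

\subsection{The fixed point is isolated}

In this subsection $P$ is admissible with $\delta=0$. So is each rescaled process $s^{-1/2}\fh_{s^{3/2}t}(sx)$, which we denote by $P^{(s)}$. Let
\[d(P)=\sup_{f\in\cC}\|P_1f-P^0_1f\|_2.\]

\begin{prop}\label{p.rigid}
There is an absolute constant $T_0$ such that, if $T\ge T_0$ and $d(P^{(s)})\le T^{-4}$ for all $s\le1$, then $d(P)\le T^{-8}$. Consequently, if $d(P^{(s)})\le T_0^{-4}$ for all $s\le1$, then $P=P^0$.
\end{prop}

The second claim follows by applying the first to every $P^{(s)}$ and iterating. To prove the first, assume its hypothesis and set
\[K=T^{1/1000},\qquad\sigma=T^{-400}.\]
All lengths below lie between two fixed powers of $T$. A quantity is \emph{negligible}, written $\negl$, if it is $O(T^{-q})$ for every $q$, uniformly in $P$. An event is \emph{likely} if its complement has negligible probability. If $\|\varphi'\|_2\le2$ and $0\le G\le T^C$, the Cameron--Martin theorem gives
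\begin{equation}\label{e.CM}
\E G(h)\le K\,\E G(h+\varphi)+\negl,
\end{equation}
and likely events remain likely after such a shift.

Besides its scaling and translation invariance, we use three facts about the landscape.
\begin{itemize}
\item[(L1)] For $y<y'$, the difference $\cA_t(y',x)-\cA_t(y,x)$ is increasing in $x$ \cite[Lem.~9.1]{DOV}.
\item[(L2)] The ratio $|\mathcal L(y,0;x,1)+(x-y)^2|/\log^2(2+|x|+|y|)$ has a supremum with finite moments of all orders \cite[Cor.~10.7]{DOV}.
\item[(L3)] Suppose $a\le t^{2/3}$ and $K|x-y_0|\sqrt a\le t$. Then any event for the increments of $\cA_t(\cdot,x)$ on $[y_0-a,y_0+a]$ has probability at most $C$ times its Brownian probability, plus $\negl$.
\end{itemize}
For $x=y_0$, (L3) is the bounded Wiener density of the parabolic Airy process \cite{Dau}. The general case follows from the stationarity of the Airy process and the Cameron--Martin theorem.

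Let $\varphi_r$ equal one on $[-r,r]$, vanish outside $[-2r,2r]$, and be linear in between. Let $\beta$ equal one on $(-\infty,1]$, vanish on $[2,\infty)$, and be linear in between. With $B$ an independent Brownian motion, define
\begin{align*}
N_{a,R}(h)&=\E_B\,\beta\Big(a^{-1}\sup_{|y|\le R}\big(h(y)-h(0)+B(y)\big)\Big),\qquad N_a=N_{a,\sigma^3},\\
O_rw(h)&=w(h+\sqrt r\varphi_r)-w(h-\sqrt r\varphi_r).
\end{align*}
The weight $N_a$ measures how much $h$ looks like a peak at the origin, and $O_rw$ measures the sensitivity of $w$ there. Note that $N_{a,R}$ is $(2/a)$-Lipschitz and decreasing in $h-h(0)$. Also $N_a(h)\le N_{2a+a'}(k)$ whenever $h-h(0)$ and $k-k(0)$ are within $a'$ of each other on $[-1,1]$.

Fix a topical cylinder function $w_0$, put $w_t=P_t^*w_0$, and define
\[\fm(r,t)=r^{-1/2}\,\E\big[N_{2\sqrt r}\;O_rw_t\big]\in[0,2].\]
The following lemma is the core of the paper. What matters is that its exponent exceeds $3/2$.

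\begin{lem}\label{l.step}
Let $R=Tr$ and $r'=K^{12}R$. If $r'\le\sigma^3$ and $t\ge R^{3/2}$, then
\[\fm(r,t)\le(r/r')^{5/3}\,\fm(r',t-R^{3/2})+\negl.\]
\end{lem}

\begin{proof}
Write $\theta=R^{3/2}$, $w=w_{t-\theta}$, $R_1=K^2R$ and $R_2=K^7R$. For a profile $k$, let $\bar k$ be $k$ made linear on $[-R_2,R_2]$. Set
\[q(h)=N_{4\sqrt r,R}(h),\qquad W(k)=N_{K^2\sqrt{R_2}}(\bar k),\qquad F(k)=W(k)\big(w(k)-w(\bar k)\big).\]
The reflection principle gives $\E q\le C/T$.

\emph{Step 1: separating the scales in the weight.} Use (A2) to couple $k^\pm\sim P_\theta^*(h\pm\sqrt r\varphi_r,\cdot)$ so that $0\le k^+-k^-\le2\sqrt r$. Then $O_rw_t(h)=\E[w(k^+)-w(k^-)\mid h]$.

The increments of $B$ inside and outside $[-R,R]$ are independent. The oscillations of $h$ and $B$ inside are likely to be at most $K\sqrt R$. Hence $N_{2\sqrt r}(h)\le q(h)N_{CK\sqrt R}(h)+\negl$ on a likely event. By Lemma \ref{l.tails}(c), the increments of $h$ and $\bar k^-$ on $[-1,1]$ are likely to be within $CK\sqrt{R_2}$ of each other. So $N_{CK\sqrt R}(h)\le W(k^-)$ on a likely event.

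Next, $\E(k^+-k^-)(y)$ is the integral of a directional derivative along a Cameron--Martin shift of bounded norm. By Lemma \ref{l.tails}(a) and Cauchy--Schwarz, it is at most $C_n\sqrt R\,(|y|/R)^{-n}$ for every $n$. Interpolating with the H\"older norms of $k^\pm$ on intervals of length $R$, we see that $\E\|\bar k^+-\bar k^-\|_\infty$ is negligible. Since $W$ and $w(\bar k)$ are Lipschitz functions of $\bar k$, we conclude that
\begin{equation}\label{e.s1}
\sqrt r\,\fm(r,t)\le\E\big[q(h)\,(F(k^+)-F(k^-))\big]+\negl.
\end{equation}

\emph{Step 2: localization.} Let $\Lambda^\pm$ be the Cameron--Martin densities of the shifts $\pm\sqrt r\varphi_r$, and put
\[\psi(h)=q(h-\sqrt r\varphi_r)\Lambda^+(h)-q(h+\sqrt r\varphi_r)\Lambda^-(h).\]
The expectation in \eqref{e.s1} equals $\E[F\,P_\theta\psi]$. Truncating $\Lambda^\pm$ at $K$ changes $\psi$ negligibly. After that, $\psi/T$ belongs to the class $\cC$ rescaled to length $R$. By Lemma \ref{l.tails}(b), we may therefore replace $F$ by its conditional expectation $f$ given the increments on $[-R_1,R_1]$. The function $f$ is increasing under perturbations supported in $[-R_1,R_1]$, because these do not change $\bar k$.

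We now bound $f$. On the likely event $\|k-\bar k\|_\infty\le K\sqrt{R_2}$,
\[|F(k)|\le W(k)\big(w(\bar k+K\sqrt{R_2}\,\varphi_{R_2})-w(\bar k-K\sqrt{R_2}\,\varphi_{R_2})\big)\le N_{2\sqrt{r'}}(k)\,O_{r'}w(k).\]
The middle expression depends on the increments in $[-R_2,R_2]$ only through their sum. Since $R_2=K^5R_1$, conditioning on the increments in $[-R_1,R_1]$ at most doubles the density of this sum, outside a negligible set. So it is likely that
\[|f|\le\omega:=2\sqrt{r'}\,\fm(r',t-\theta)+\negl.\]
We truncate $f$ at $\pm\omega$. This keeps its monotonicity and has negligible cost.

\emph{Step 3: passing to the fixed point.} The hypothesis at scale $R$ gives $\|P_\theta\psi-P^0_\theta\psi\|_2\le T^{-3}+\negl$. Thus
\begin{equation}\label{e.s3}
\sqrt r\,\fm(r,t)\le\E[f\,P^0_\theta\psi]+T^{-3}\omega+\negl.
\end{equation}
For $s\in[0,\sqrt R]$, let
\[k_s^\pm=\inf_y\big((h\pm\sqrt r\varphi_r+s\varphi_R)(y)-\cA_\theta(y,\cdot)\big).\]
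By \eqref{e.var}, $\E[f\,P^0_\theta\psi]=\E[q\,(f(k_0^+)-f(k_0^-))]$. By (L2), it is likely that every minimizer $y$, for every point $x$, satisfies $|y-x|\le KR+|x|/2$. In that case all the $k_s^\pm$ agree outside $[-3KR,3KR]$, and so
\begin{equation}\label{e.chain}
f(k_s^-)\le f(k_s^+)\le f(k^-_{s+2\sqrt r}).
\end{equation}

If $k_s^+\ne k_s^-$, then some $x\in[-3KR,3KR]$ has a minimizer for $k_s^-$ in $[-2r,2r]$. By (L1) and the modulus of continuity at scale $r$, this implies, outside a negligible set, the event
\[\Sigma=\big\{h(\pm y)-h(0)\ge\cA_\theta(\pm y,\mp3KR)-\cA_\theta(0,\mp3KR)-K\sqrt r\ \text{ for }0\le y\le R/K^5\big\},\]
where both signs are required. Neither $\Sigma$ nor $q$ is changed by adding $s\varphi_R$ to $h$. Apply \eqref{e.CM} with this shift, and average over the multiples $s$ of $2\sqrt r$ in $[0,\sqrt R)$. By \eqref{e.chain} the sum telescopes, and we obtain
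\begin{equation}\label{e.tele}
\E[f\,P^0_\theta\psi]\le CKT^{-1/2}\,\omega\,\E[q\uno_\Sigma]+\negl.
\end{equation}

\emph{Step 4: a peak is rarely a valley.} The function $q$ is decreasing in $h-h(0)$, while $\Sigma$ is increasing. By Harris' inequality, $\E[q\uno_\Sigma]\le CT^{-1}\pp(\Sigma)$.

Given the landscape, the two halves of $\Sigma$ are independent, with conditional probabilities $p_+$ and $p_-$, say. So $\pp(\Sigma)\le(\E p_+^2\,\E p_-^2)^{1/2}$. Let $B_0,B_1,B_2$ be independent Brownian motions. By (L3),
\[\E p_\pm^2\le C\,\pp\big(B_1\wedge B_2\ge B_0-K\sqrt r\text{ on }[0,R/K^5]\big)+\negl.\]
The processes $B_1-B_0$ and $B_2-B_0$ have correlation $\frac12$. So this is the survival probability of a planar Brownian motion in a wedge of angle $2\pi/3$, for which the exponent is $\frac34$ \cite{Spi}. Hence $\pp(\Sigma)\le C(K^7/T)^{3/4}$.

Inserting these bounds in \eqref{e.s3} and \eqref{e.tele}, and using $\sqrt{r'/r}=K^6\sqrt T$, we get
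\[\fm(r,t)\le CK^{13}T^{-7/4}\,\fm(r',t-\theta)+\negl.\]
For large $T$, the coefficient is smaller than $(K^{12}T)^{-5/3}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.rigid}]
Let $f\in\cC$. By interpolation on a grid of mesh $T^{-40}$, we may assume that $f$ is a cylinder function, at a cost $T^{-19}$ in $L^2$. By Lemma \ref{l.tails}(b), the function $P_1f-P_1^0f$ is within $T^{-19}$ of a cylinder function $g$ of the increments on a grid of the same mesh in $[-K,K]$, with $|g|\le2$. Both $f$ and $g$ are dominated by $T^{42}$ times an average of point values of $h$. Call this average $w_0$ in the case of $g$. It is enough to show that $|\E[g\,(P_1f-P_1^0f)]|\le T^{-17}$.

With $u_t=P_t^*g$ and $v_t=P^0_{1-t}f$, this expectation is $\E[u_1v_1]-\E[u_0v_0]$. Let $n$ be a large absolute constant, and put
\[r=\sigma^3(K^{12}T)^{-n},\qquad b=K^{-3}r.\]
By Lemma \ref{l.tails}(c) and scaling, $u_t$ and $v_t$ move by at most $CT^{42}\sigma^{1/3}$ in $L^2$ during a time $\sigma$. Together with \eqref{e.Q}, this reduces the claim to showing that the bound in Lemma \ref{l.comm} is at most $T^{-18}$ for $t\in[\sigma,1-\sigma]$.

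By Lemma \ref{l.tails}(a), the region $|x'|>K$ contributes negligibly. On the remaining region it is likely that $o_b\le K\sqrt b$. So, with $I_z=[z-3b,z+3b]$, the bound is at most
\begin{equation}\label{e.overlap}
CKb^{-1/2}\sum_{z\in b\zz,\ |z|\le K}\E\big[|\pi_{u_t}|(h;I_z)\,|\pi_{v_t}|(h';I_z)\big]+\negl.
\end{equation}

By \eqref{e.var}, $|\pi_{v_t}|(h';I_z)$ is at most $T^{42}$ times an average, over points $x\in[-1,1]$, of the conditional probability that $h'+\cA_{1-t}(\cdot,x)$ has a maximizer in $I_z$. If it does, then outside a negligible set the value at $z$ is within $K\sqrt b$ of the maximum. We may also replace $h'$ by $h$ on $[z-1,z+1]$, at the cost of another $K\sqrt b$. By (L3) with $a=\sigma^3$, it is therefore likely that
\[|\pi_{v_t}|(h';I_z)\le CT^{42}N_{2K\sqrt b}(h(z+\cdot))+\negl.\]

After translating $w_0$, we may take $z=0$. We have $|\pi_{u_t}|(I_0)\le T^{42}\pi_{w_t}(\varphi_r)$. Apply \eqref{e.CM} with the shifts $s\varphi_r$, and average over $|s|\le\sqrt r$. For these $s$ we have $N_{2K\sqrt b}(h+s\varphi_r)\le N_{2\sqrt r}(h)$, and the integral of $\pi_{w_t}(h+s\varphi_r;\varphi_r)$ is $O_rw_t(h)$. So each term of the sum in \eqref{e.overlap} is at most $T^{85}\fm(r,t)+\negl$.

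Now apply Lemma \ref{l.step} $n$ times, which uses a total time less than $\sigma$. It gives $\fm(r,t)\le2(K^{12}T)^{-5n/3}+\negl$. Hence \eqref{e.overlap} is at most
\[T^Cb^{-3/2}(K^{12}T)^{-5n/3}+\negl\le T^{C'-n/6}+\negl,\]
with $C'$ independent of $n$. Choose first $n$ and then $T_0$ large enough.
\end{proof}

\subsection{Proof of Theorem \ref{t.gen}}

Fix a metric for weak convergence. Let $\Delta(P)$ be the distance between the joint law of the increments of $(\fh_0,\fh_1)$ under $P$ and the same law under $P^0$. Define $\Delta(\ell,\nu)$ in the same way for the rescaled gas.

The set $\cC$ is relatively compact in $L^2$. By Lemma \ref{l.tails}(b), so is the set of all $P_1f$ with $f\in\cC$ and $P$ admissible with zero viscosity. Therefore $\Delta(P)\to0$ implies $d(P)\to0$ on this class. By Proposition \ref{p.rigid}, applied to $P^{(1/2)}$, there is an $\varepsilon>0$ such that for these processes
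\begin{equation}\label{e.iso}
\Delta(P^{(s)})\le\varepsilon\ \text{ for all }s\le\tfrac12\quad\Longrightarrow\quad P=P^0.
\end{equation}
Since the KPZ equation converges to the fixed point, we can choose $\delta_0\in(0,1]$ so that $\Delta(P^\delta)\le\varepsilon/2$ for all $\delta\le\delta_0$.

\emph{Large $\nu$.} Call $\ell$ \emph{bad} for $\nu$ if the viscosity is at most $\delta_0$ and $\Delta(\ell,\nu)>\varepsilon$. We claim that there are no bad scales when $\nu$ is large. Otherwise, take $\nu_n\to\infty$ having bad scales, and let $\ell_n$ be a bad scale smaller than twice their infimum. Then $\ell_n\to\infty$. By Proposition \ref{p.adm}, a subsequence converges to an admissible $P$ with viscosity $\delta\le\delta_0$ and $\Delta(P)\ge\varepsilon$.

If $\delta>0$, this contradicts Proposition \ref{p.weak}. Suppose $\delta=0$, and fix $s\le\frac12$. For large $n$, the scale $s\ell_n$ has viscosity below $\delta_0$ and is not bad. So $\Delta(P^{(s)})\le\varepsilon$, and \eqref{e.iso} gives $P=P^0$, again a contradiction. This proves the claim for all $\nu$ above some $\nu_0$.

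For fixed $\nu\ge\nu_0$, every subsequential limit as $\ell\to\infty$ now satisfies the hypothesis of \eqref{e.iso}. So it equals $P^0$.

\emph{All $\nu$.} Let $f,g$ be bounded cylinder functions of the increments, and set
\[\Phi_\ell(\nu)=\E[g(\fh^\ell_0)f(\fh^\ell_1)]=\langle g_\ell,e^{\tau\cG_\nu}f_\ell\rangle_{L^2(\mu)}.\]
The time $\tau$ and the local functions $f_\ell,g_\ell$ do not depend on $\nu$. Write
\[\cG_\nu=\tfrac12(\cG-\cG^*)+(\nu+\tfrac12)(\cG+\cG^*),\]
and let $\Pi_n$ be the conditional expectation given $\eta|_{[-n,n]}$. The finite rank operator $\Pi_n\cG_\nu\Pi_n$ is dissipative on the half-plane $\operatorname{Re}\nu>-\frac12$. So $\langle g_\ell,e^{\tau\Pi_n\cG_\nu\Pi_n}f_\ell\rangle$ is analytic there, and bounded by $\|f\|_\infty\|g\|_\infty$. For real $\nu\ge0$ it converges to $\Phi_\ell(\nu)$ by the Trotter--Kato theorem, since local functions are a core. By Vitali's theorem, $\Phi_\ell$ extends analytically to the half-plane, with the same bound.

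We have shown that $\Phi_\ell(\nu)$ converges to the constant $\E[g\,P_1^0f]$ for all $\nu\ge\nu_0$. By Vitali's theorem again, it does so on the whole half-plane. Thus, for every fixed $\nu\ge0$, every subsequential limit has $P_1=P_1^0$ on functions of the increments. Replacing $\ell$ by $t^{2/3}\ell$ gives the same identity at time $t$. An admissible process is determined by its action on these functions, so the limit is $P^0$. This proves Theorem \ref{t.gen}, and with it Theorem \ref{t.main}. \qed

\end{document}
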